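\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{example}{Example}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\PE}{PE}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\diam}{diam}
\newcommand{\F}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\op}{\mathrm{op}}

\title{Isomorphisms of unit groups of simple rings and \(C^*\)-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the isomorphism problem for the unit groups of a class of simple rings
that need not contain non-trivial idempotents. Modulo the centers, every
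isomorphism between such groups is induced by a ring isomorphism or
anti-isomorphism. The class contains all non-artinian simple regular rings, all
purely infinite simple rings, and all infinite-dimensional simple unital
\(C^*\)-algebras. We deduce the analogue of Dye's theorem for all these
\(C^*\)-algebras: both the general linear group and the unitary group, considered
as abstract groups, determine the algebra up to passing to the opposite one. The
proof rebuilds the ring from root subgroups without Weyl elements.
\end{abstract}

\section{Introduction}

Let \(R\) be an associative unital ring, \(\GL(R)\) be its group of units, and
\(\PGL(R)\) be the factor-group of \(\GL(R)\) by the central units. A ring
isomorphism \(\theta \colon R \to S\) induces a group isomorphism
\(g \mapsto \theta(g)\), and an anti-isomorphism induces
\(g \mapsto \theta(g)^{-1}\). We call these maps, as well as their restrictions
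to subgroups, \emph{standard}. The isomorphism problem asks for which rings
there are no other isomorphisms.

For matrices over fields the answer goes back to O.~Schreier and
B.\,L.~van der Waerden \cite{svdw}. Isomorphisms between the unit groups of
\(n \times n\) matrix rings over arbitrary rings were described by I.~Golubchik
and A.~Mikhalev \cite{gol-mikh} and by E.~Zelmanov \cite{zelmanov} for
\(n \geq 3\) and invertible \(2\), and by I.~Golubchik \cite{golubchik} for
\(n \geq 4\). G.~Ehrlich \cite{ehrlich} treated continuous regular rings of
characteristic different from \(2\).

The parallel problem for operator algebras starts with H.~Dye \cite{dye}. He
proved that a von Neumann factor not of type \(\mathrm I_{2n}\) is determined by
its abstract unitary group up to a linear or conjugate-linear
\(*\)-isomorphism. A.~Al-Rawashdeh, A.~Booth, and T.~Giordano \cite{abg} took up
the question for simple \(C^*\)-algebras. They recovered classifiable Kirchberg
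algebras from the abstract unitary groups, and simple AH-algebras of slow
dimension growth and real rank zero from the topological ones. T.~Giordano and
A.~Sierakowski \cite{gs} did the same for the general linear groups. A.~Chand and
L.~Robert \cite{chand-robert} proved automatic continuity for special unitary
groups under regularity assumptions, which hold for simple purely infinite
algebras and for classifiable ones. To our knowledge, for arbitrary simple
\(C^*\)-algebras both versions of the question have remained open.

The algebraic methods in this area rely on idempotents or matrix units, usually
through elements of finite order. But a simple \(C^*\)-algebra may have no
idempotents except \(0\) and \(1\), as the Jiang--Su algebra and the reduced
\(C^*\)-algebras of free groups show. Then all its units of finite order are
scalar. We use zero divisors instead. Let us call a simple ring \emph{diffuse} if
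\begin{enumerate}[label = {(D\arabic*)}]
    \item \label{d-sep} for every non-zero right ideal \(A\) and every non-zero
    left ideal \(B\) there are non-zero \(a \in A\) and \(b \in B\) with
    \(ba = 0\);
    \item \label{d-sum} the identity is a sum of elements each having a non-zero
    left annihilator and a non-zero right annihilator.
\end{enumerate}
Non-artinian simple regular rings, purely infinite simple rings, and
infinite-dimensional simple unital \(C^*\)-algebras are diffuse. Our main result
holds in every characteristic.

\begin{theorem*}
    Let \(R\) and \(S\) be diffuse simple rings. Then every isomorphism between
    non-trivial normal subgroups of \(\PGL(R)\) and \(\PGL(S)\) is standard.
\end{theorem*}

Simplicity alone is not enough, since all complex Weyl algebras have the unit
group \(\mathbb C^*\). For \(C^*\)-algebras we obtain the following statement,
with no assumptions of separability, nuclearity, or regularity.

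\begin{theorem*}
    For infinite-dimensional simple unital \(C^*\)-algebras \(\cA\) and \(\cB\)
    the following are equivalent:
    \begin{itemize}
        \item \(\GL(\cA)\) and \(\GL(\cB)\) are isomorphic as abstract groups;
        \item \(\U(\cA)\) and \(\U(\cB)\) are isomorphic as abstract groups;
        \item \(\cA\) is \(*\)-isomorphic to \(\cB\) or to \(\cB^\op\).
    \end{itemize}
    Moreover, every isomorphism \(\U(\cA) \to \U(\cB)\) is the product of a
    character and a linear or conjugate-linear \(*\)-isomorphism.
\end{theorem*}

The method comes from the work of E.~Voronetsky \cite{vor-a, vor-bc}. He showed
that a ring may be rebuilt from root subgroups without any Weyl elements,
provided that each root subgroup is generated by commutators of the other ones.
Identities are proved there by factoring a root element through an unused index,
and the diagonal part of the ring is obtained from products of off-diagonal
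elements. A diffuse ring has plenty of such root subgroups, of type
\(\mathsf A_\ell\) for every \(\ell\). We use this idea, though not the theorems of
\cite{vor-a, vor-bc}, because there are two new difficulties. We have to prove
that an abstract isomorphism sends root elements to unipotent ones. Also, a
single system of root subgroups generates only a small part of the group, so the
ring has to be assembled from all such systems at once.

Several other ideas are borrowed. The first half of the proof of lemma
\ref{extract} is a variant of the extraction of transvections \cite{bass} and of
the double commutator argument \cite{higman}. For \(C^*\)-algebras, normal
subgroups as in lemma \ref{normal} were studied in \cite{robert}. Central
extensions are handled as in \cite{steinberg}. Lemma \ref{continuity} adapts the
continuity argument of van der Waerden \cite{vdw}, see also \cite{chand-robert}.

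Here is the plan of the paper. Section \(2\) introduces frames and their root
subgroups, and section \(3\) describes the subgroups normalized by them. In
section \(4\) we show that isomorphisms preserve the unipotency of root elements.
Section \(5\) completes the proof of the main theorem \ref{main}. Theorems
\ref{cstar-gl} and \ref{cstar-u} on \(C^*\)-algebras are proved in section \(6\).

\section{Frames in diffuse rings}

All rings are associative with \(1 \neq 0\). For subsets \(X\), \(Y\) of a ring,
\(XY\) denotes the additive span of the products. Group commutators are
\([g, h] = g h g^{-1} h^{-1}\). If \(R\) is simple, \(A\) is a right ideal,
\(B\) is a left ideal, and \(c \in R\), then the two-sided ideal \(BcA\) is
either \(0\) or \(R\). Also, \(AB \neq 0\) if \(A\) and \(B\) are non-zero. Note
that the opposite of a diffuse ring is diffuse.

\begin{example}
    Let \(R\) be a non-artinian simple ring in which every non-zero right ideal
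    contains a non-zero idempotent. This covers the regular and the purely
    infinite cases. Then \(R\) is diffuse. Indeed, if \(BA = 0\), then
    \ref{d-sep} is clear. Otherwise there is a non-zero idempotent \(e = ba\)
    with \(a \in A\), \(b \in B\). Since \(R\) has no minimal right ideals, there
    is an idempotent \(f \in eRe\) distinct from \(0\) and \(e\). The elements
    \(af\) and \((e - f) b\) satisfy \ref{d-sep}. Any non-trivial idempotent
    \(f\) gives \ref{d-sum} by \(1 = f + (1 - f)\).
\end{example}

\begin{example} \label{ex-cstar}
    An infinite-dimensional simple unital \(C^*\)-algebra \(\cA\) is diffuse.
    Suppose that \(c = ba \neq 0\) for \(a \in A\), \(b \in B\). Choose a
    continuous function \(f \geq 0\) vanishing near \(0\) with
    \(f(c^* c) \neq 0\), and let \(D\) be the hereditary subalgebra generated by
    \(f(c^* c)\). By the functional calculus there is \(s \in \cA\) such that
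    \(sc\) acts on \(D\) as the identity from both sides. Since \(\cA\) has no
    minimal projections, \(D\) contains non-zero \(r\), \(r'\) with
    \(r' r = 0\). The elements \(ar\) and \(r' s b\) satisfy \ref{d-sep}. For
    \ref{d-sum} write \(1 = g(h) + (1 - g(h))\), where \(h\) is non-scalar and
    self-adjoint, and the function \(g\) equals \(0\) near one point of its
    spectrum and \(1\) near another.
\end{example}

From now on \(R\) is a diffuse simple ring. The letter \(A\) always denotes a
right ideal and the letter \(B\) a left ideal. The procedure from the next lemma
is called \emph{shrinking}.

\begin{lemma} \label{shrink}
    Suppose that \(B_i c_i A_i \neq 0\) for \(1 \leq i \leq n\), where
    \(c_i \in R\). Consider finitely many equations of the form
    \(B_i r A_j = 0\) with \(r \in R\) and \(i \neq j\). Then we may replace the
    ideals occurring in these equations by smaller ones in such a way that the
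    equations hold and all the inequalities are preserved.
\end{lemma}
\begin{proof}
    It suffices to consider a single equation \(B_i r A_j = 0\). Choose
    \(a \in A_j\), \(b \in B_j\) with \(p = b c_j a \neq 0\). The elements with
    essential right annihilators form a proper two-sided ideal
    \cite[\S 7A]{lam}, and this ideal is zero. Hence there is a non-zero right
    ideal \(I\) such that \(px \neq 0\) for all \(0 \neq x \in I\). Replace
    \(A_j\) by \(aI\), so that \(B_j c_j a' \neq 0\) for all
    \(0 \neq a' \in A_j\). Symmetrically, we may assume that
    \(b' c_i A_i \neq 0\) for all \(0 \neq b' \in B_i\). If \(B_i r \neq 0\),
    then \ref{d-sep} gives non-zero \(a' \in A_j\), \(b' \in B_i\) with
    \(b' r a' = 0\), and we pass to \(a' R\) and \(R b'\).
\end{proof}

A \emph{cell} is a pair \((A, B)\) with \(BA \neq 0\), i.e. \(BA = R\). It
\emph{lies in} a cell \((A', B')\) if \(A \subseteq A'\) and \(B \subseteq B'\).
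A \emph{frame} of rank \(n\) is a family \(\F\) of \(n\) cells \((A_i, B_i)\)
such that \(B_i A_j = 0\) for \(i \neq j\). By lemma \ref{shrink}, any finite
family of cells, possibly with repetitions, may be shrunk to a frame. In
particular, frames of all ranks lie in any given cell.

For a frame \(\F\) and \(i \neq j\) let \(V_{ij} = A_i B_j\). The groups
\(1 + V_{ij}\) are the \emph{root subgroups} of \(\F\). We have
\(V_{ij} V_{kl} = 0\) for \(j \neq k\), and
\begin{equation} \label{comm}
    V_{ij} V_{jk} = V_{ik},
    \qquad
    [1 + x, 1 + y] = 1 + xy
    \quad (x \in V_{ij},\, y \in V_{jk})
\end{equation}
for distinct \(i\), \(j\), \(k\). These are the
\(\mathsf A_{n - 1}\)-commutator relations together with the idempotency
condition. The group \(\E(\F)\) generated by the root subgroups is perfect for
\(n \geq 3\). In this case a subgroup normalized by \(\E(\F)\) and containing one
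root subgroup contains all of them. Let \(\E(R)\) be the subgroup generated by
\(\E(\F)\) for all frames of rank \(4\), it also contains \(\E(\F)\) for frames of
larger ranks. This is a perfect normal subgroup of \(\GL(R)\). Its image in
\(\PGL(R)\) is denoted by \(\PE(R)\).

A \emph{spare cell} for a frame is a cell that may be added to it to give a
frame. A \emph{spare cell} for a pair \((A, B)\) is a cell \((A', B')\) with
\(B' A = B A' = 0\). A pair \((A, B)\) of non-zero ideals is \emph{small} if
\(BA = 0\) and it has a spare cell. The elements of \(AB\) for small pairs are
also called \emph{small}. Clearly, \(\E(R)\) is generated by elements \(1 + x\)
with small \(x\).

\begin{lemma} \label{embed}
    Let \((A, B)\) be a small pair with a spare cell \(\gamma\) and
    \(n \geq 3\). Then there is a frame of rank \(n\) such that \(A_1 = A\),
    \(B_2 = B\), and the cells with the indices \(3, \ldots, n\) lie in
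    \(\gamma\).
\end{lemma}
\begin{proof}
    Start with the cells \((A, R)\), \((R, B)\), and \(n - 2\) copies of
    \(\gamma\). The equations \(B_i A_j = 0\), \(i \neq j\), involving \(A_1\) or
    \(B_2\) already hold. Apply lemma \ref{shrink} to the remaining ones.
\end{proof}

\section{Subgroups normalized by root subgroups}

We say that \(h \in R\) is \emph{scalar} on a frame \(\F\) if there is a central
element \(\lambda\) such that \(B_i (h - \lambda) A_j = 0\) for all \(i\) and
\(j\). Such \(\lambda\) is unique, and it is determined by any single cell. For
subgroups \(K\) and \(N\) of a group, \(K^N\) is the subgroup generated by the
\(N\)-conjugates of \(K\).

\begin{lemma} \label{extract}
    Let \(\F\) be a frame of rank at least \(4\) and \(N \leq \GL(R)\) be a
    subgroup normalized by \(\E(\F)\) but not containing \(\E(\F)\). Then every
    \(h \in N\) is scalar on \(\F\), the corresponding map
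    \(h \mapsto \lambda_h\) is a homomorphism, and the group
    \([N, N] \cap \E(\F)^N\) is nilpotent.
\end{lemma}
\begin{proof}
    First we show that \(B_i h A_j = 0\) for \(h \in N\) and \(i \neq j\).
    Suppose that \(B_1 h A_2 \neq 0\). By lemma \ref{shrink} there are
    \(A_2' \subseteq A_2\), \(B_3' \subseteq B_3\), \(B_4' \subseteq B_4\) such
    that
    \[
        B_3' h^{-1} A_2' = B_4' h A_2' = 0, \qquad B_4' A_4 \neq 0,
    \]
    and in addition
    \begin{itemize}
        \item \(B_1 h A_2' \neq 0\) and \(B_3' h^{-1} A_3 \neq 0\) in the case
        \(B_3 h^{-1} A_3 \neq 0\);
        \item \(B_2 A_2' \neq 0\) and \(B_3' A_3 \neq 0\) in the case
        \(B_3 h^{-1} A_3 = 0\).
    \end{itemize}
    For \(x \in A_2' B_3'\) the element
    \(g = [h, 1 + x] = 1 + h x h^{-1} - x\) lies in \(N\) and
    \(B_4' (g - 1) = 0\). In the first case
    \(B_1 (g - 1) A_3 = B_1 h x h^{-1} A_3\), and in the second case
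    \(B_2 (g - 1) A_3 = B_2 x A_3\). So we may choose \(x\) and
    \(l \in \{1, 2\}\) with \(B_l (g - 1) A_3 = R\). Let \(k = 3 - l\). For
    \(z \in A_3 B_4'\) and \(w \in V_{kl}\) we have
    \[
        [g, 1 + z] = 1 + (g - 1) z,
        \qquad
        [1 + w, 1 + (g - 1) z] = 1 + w (g - 1) z.
    \]
    Hence \(N\) contains \(1 + A_k B_4'\). Taking commutators with
    \(1 + V_{43}\) we get \(1 + V_{k3} \leq N\), so \(\E(\F) \leq N\), a
    contradiction.

    Now let \(i \neq j\), \(a_i \in A_i\), \(b_i \in B_i\), \(a_j \in A_j\),
    \(b_j \in B_j\), \(r \in R\), and \(v = a_i r b_j\). The equation
    \(b_i (1 + v) h (1 - v) a_j = 0\) means that
    \[
        (b_i a_i)\, r\, (b_j h a_j) = (b_i h a_i)\, r\, (b_j a_j).
    \]
    Write \(1 = \sum_t b^{(t)} a^{(t)}\) with \(b^{(t)} \in B_i\),
    \(a^{(t)} \in A_i\), and put \(\lambda = \sum_t b^{(t)} h a^{(t)}\).
    Summation gives \(r b_j h a_j = \lambda r b_j a_j\). Thus
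    \(B_j (h - \lambda) A_j = 0\) for all \(j \neq i\), and \(\lambda\) is central
    because \(B_j A_j = R\). Repeating this with another index \(i\), we see that
    \(h\) is scalar on \(\F\).

    For \(h, h' \in N\), \(v \in V_{12}\), \(b \in B_1\), \(a \in A_2\) we have
    \[
        0 = b h (1 + v) h' (1 - v) a
        = (\lambda_h \lambda_{h'} - \lambda_{h h'})\, b v a,
    \]
    so \(\lambda\) is a homomorphism. Finally, let \(X = \sum h A_i\) and
    \(Y = \sum B_i h\), where \(h\) runs over \(N\) and \(i\) is arbitrary. Then
    \(\E(\F)^N \subseteq 1 + XY\), and \(Y (n - 1) X = 0\) for \(n \in [N, N]\).
    Therefore \((n_1 - 1) (n_2 - 1) (n_3 - 1) = 0\) for all
    \(n_1, n_2, n_3 \in [N, N] \cap \E(\F)^N\), and this group is nilpotent.
\end{proof}

\begin{lemma} \label{scalar}
    Let \(I\) be a non-zero right ideal and \(h \in R\) be scalar on all frames
    of rank \(4\) lying in \((I, R)\). If \(\lambda\) is the scalar for one of
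    these frames, then \((h - \lambda) I = 0\).
\end{lemma}
\begin{proof}
    Otherwise \(B_0 (h - \lambda) A_0 \neq 0\) for \(A_0 = I\), \(B_0 = R\).
    Shrink these ideals and the chosen frame so that
    \(B_0 A_i = B_i A_0 = 0\) for \(1 \leq i \leq 4\), keeping the inequality.
    Replacing the first cell by \((A_0 + A_1, B_0 + B_1)\) we again get a frame
    lying in \((I, R)\). The scalar of \(h\) on it is \(\lambda\), as the second
    cell shows. Hence \(B_0 (h - \lambda) A_0 = 0\), a contradiction.
\end{proof}

\begin{lemma} \label{normal}
    The ring \(R\) is additively spanned by \(\E(R)\). Every non-central subgroup
    of \(\GL(R)\) normalized by \(\E(R)\) contains \(\E(R)\). Consequently, if
    \(\PE(R) \leq G \leq \PGL(R)\), then \(\PE(R)\) is the smallest non-trivial
    normal subgroup of \(G\) and has trivial centralizer in \(G\).
\end{lemma}
\begin{proof}
    The span of \(\E(R)\) is a subring. It contains all small elements by lemma
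    \ref{embed}. Let \(a \neq 0\) have the left annihilator \(B \neq 0\) and
    \(b \neq 0\) have the right annihilator \(A \neq 0\). Shrink the cells
    \((R, B)\), \((R, B)\), \((A, R)\), \((A, R)\) to a frame. The pairs
    \((aR, B_1)\) and \((A_3, Rb)\) are small, so the span contains
    \(aRb = (a B_1) V_{13} (A_3 b)\). The first claim follows from \ref{d-sum}.

    Let \(N\) be non-central and normalized by \(\E(R)\). By lemmas \ref{extract}
    and \ref{scalar} it contains \(\E(\F)\) for some frame \(\F\) of rank \(4\).
    Given another such frame \(\F'\), shrink \(\F \cup \F'\) to a frame \(\F''\).
    Since \(N\) contains a root subgroup of \(\F''\), it contains \(\E(\F'')\).
    In particular, it contains an element that is not scalar on \(\F'\), so
    \(\E(\F') \leq N\) by lemma \ref{extract}. The last claim follows, since the
    centralizer of \(\PE(R)\) is a normal subgroup not containing the non-trivial
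    perfect group \(\PE(R)\).
\end{proof}

\section{Images of root subgroups}

In this section and the next one, \(R\) and \(S\) are diffuse simple rings and
\(\varphi \colon \PE(R) \to \PE(S)\) is an isomorphism. Let
\(\Gamma \leq \E(R) \times \E(S)\) be the group of pairs whose classes correspond
under \(\varphi\). The projections \(\rho \colon \Gamma \to \E(R)\) and
\(\sigma \colon \Gamma \to \E(S)\) are surjective. Their kernels consist of pairs
of central units, so they are central in \(\Gamma\). We repeatedly use the
following elementary facts.
\begin{enumerate}[label = {(Z\arabic*)}]
    \item \label{z-perf} If \(K, N \leq \Gamma\), \(K\) is perfect, and
    \(\rho(K) \leq \rho(N)\) or \(\sigma(K) \leq \sigma(N)\), then \(K \leq N\).
    \item \label{z-comm} If \(g \in \Gamma\) commutes with \(u\) and \(v\) modulo
    the center, then it commutes with \([u, v]\).
    \item \label{z-unip} If \(x^2 = y^2 = 0\) in a simple ring and
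    \(1 + x = z (1 + y)\) for central \(z\), then \(z = 1\).
\end{enumerate}
For a frame \(\F\) in \(R\) of rank at least \(4\), let \(K_\F\) be the derived
subgroup of \(\rho^{-1}(\E(\F))\). It is perfect and \(\rho(K_\F) = \E(\F)\). Put
\(\delta(g) = \sigma(g) - 1\) for \(g \in \Gamma\). For a subgroup
\(K \leq \Gamma\) let \(\delta(K)\) be the additive span of all \(\delta(k)\),
\(k \in K\). The augmentation ideal of a perfect group is idempotent, so
\(\delta(K_\F) \delta(K_\F) = \delta(K_\F) \neq 0\).

\begin{lemma} \label{minimal}
    Let \(K = K_\F\) and \(I\) be a right ideal of \(S\) such that
    \(\sigma(K) I \subseteq I\). Then either \(\delta(K) \subseteq I\) or
    \(\delta(K) I = 0\). The symmetric statement holds for left ideals.
\end{lemma}
\begin{proof}
    The set \(N = \{ g \in \Gamma \mid \delta(g) \in I \}\) is a subgroup
    normalized by \(K\). Suppose that \(I \neq 0\) and \(K \not\leq N\). Then
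    \(\E(\F) \not\leq \rho(N)\) by \ref{z-perf}, so \([N, N] \cap K^N\) is
    nilpotent by lemma \ref{extract}.

    Let \(\mathcal G\) be a frame of rank \(4\) in \(S\) lying in \((I, S)\) and
    \(L\) be the derived subgroup of \(\sigma^{-1}(\E(\mathcal G))\). This is a
    non-trivial perfect subgroup of \(N\), hence \(L \not\leq K^N\) and
    \(\E(\mathcal G) \not\leq \sigma(K^N)\). But \(\E(\mathcal G)\) normalizes
    \(\sigma(K^N)\). By lemma \ref{extract} applied to \(S\), the elements of
    \(\sigma(K^N)\) are scalar on \(\mathcal G\). The scalars are equal to \(1\),
    since \(K^N\) is perfect. Now \(\delta(K) I = 0\) by lemma \ref{scalar}. For
    left ideals replace \(S\) by \(S^\op\) and \(\sigma(g)\) by
    \(\sigma(g)^{-1}\).
\end{proof}

The next lemma is the main step. It uses the theorem of C.~Stuth \cite{stuth}
that every solvable subnormal subgroup of the multiplicative group of a division
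ring is central.

\begin{lemma} \label{orth}
    Let a frame in \(R\) be the disjoint union of frames \(\F\) and \(\F'\) of
    ranks at least \(4\). Then \(\delta(K_\F)\, \delta(K_{\F'}) = 0\).
\end{lemma}
\begin{proof}
    Let \(1\), \(2\), \(3\) be indices of \(\F\) and \(p\), \(q\) be indices of
    \(\F'\). The groups \(K = K_\F\) and \(K' = K_{\F'}\) commute by
    \ref{z-comm}. Suppose that the claim is false. Then
    \(\{ k \in K \mid \delta(k) \delta(K') = 0 \}\) is a proper normal subgroup
    of \(K\). By \ref{z-perf} its image under \(\rho\) does not contain
    \(1 + V_{23}\). So there is \(k \in K\) with \(\rho(k) \in 1 + V_{23}\) such
    that \(\kappa = \delta(k)\) satisfies \(\kappa \delta(k') \neq 0\) for some
    \(k' \in K'\).

    Apply lemma \ref{minimal} to \(K'\) and \(\kappa S\), and also to \(K\) and
    \(\delta(k') S\). We get
    \[
        \kappa S \subseteq \delta(K) S \subseteq \delta(k') S
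        \subseteq \delta(K') S \subseteq \kappa S,
    \]
    so these right ideals coincide. Moreover,
    \[
        \kappa^2 S = \kappa\, \delta(K') S = \delta(K') \kappa S
        = \delta(K') \delta(K') S = \kappa S.
    \]
    The same holds for left ideals. Thus \(\kappa = \kappa^2 s = t \kappa^2\) for
    some \(s, t \in S\). The element \(e = \kappa s = t \kappa\) is a non-zero
    idempotent with
    \[
        eS = \kappa S = \delta(K) S = \delta(K') S,
        \qquad
        Se = S \kappa = S \delta(K) = S \delta(K').
    \]
    An element commuting with \(\kappa\), or with all of \(\sigma(K')\),
    preserves both \(eS\) and \(Se\), so it commutes with \(e\).

    Let \(P \leq \Gamma\) be generated by \(K'\) and \(\rho^{-1}(1 + V_{1p})\).
    Let \(Z\) be the centralizer of \(\sigma(P)\) in the ring \(S\) and
    \(C = \sigma^{-1}(Z)\). The groups \(1 + V_{12}\) and \(1 + V_{23}\) commute
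    with \(\E(\F')\) and \(1 + V_{1q}\). Since \(V_{1p} = V_{1q} V_{qp}\), their
    preimages commute with \(P\) by \ref{z-comm}, and so lie in \(C\). In
    particular, \(\kappa \in Z\). It follows that \(e\) is a central idempotent
    of \(Z\).

    We claim that \(\Delta = eZ\) is a division ring. If \(0 \neq c \in \Delta\),
    then \(\delta(K') c \neq 0\), because \(e \in S \delta(K')\). By lemma
    \ref{minimal} we have \(cS = eS\), and symmetrically \(Sc = Se\). So \(c\) is
    invertible in \(eSe\), and its inverse commutes with \(\sigma(P)\). Further,
    \(\sigma(C) = \E(S) \cap Z\) is normal in \(\GL(Z)\), hence \(e \sigma(C)\)
    is normal in \(\GL(\Delta)\).

    If \(g \in \rho(C)\), then \(g\) commutes with \(1 + V_{1p}\) modulo the
    center, hence exactly by \ref{z-unip}. Therefore
    \(g A_1 = g V_{1p} R = V_{1p} R = A_1\). It follows that
    \(g V_{12} g^{-1} = A_1 B_2 g^{-1}\), and the product of any two such sets is
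    zero. So the normal closure \(M\) of \(\rho^{-1}(1 + V_{12})\) in \(C\) is
    solvable. By Stuth's theorem \(e \sigma(M)\) is central in \(\Delta\).

    Finally, choose \(x \in V_{12}\), \(y \in V_{23}\) with \(xy \neq 0\), and let
    \(u \in K\) be the commutator of preimages of \(1 + x\) and \(1 + y\). Then
    \(e \sigma(u) = e\), so \(\delta(u) = e \delta(u) = 0\). But
    \(\rho(u) = 1 + xy\) is not central, a contradiction.
\end{proof}

\begin{lemma} \label{square}
    Let \(\F\) be a frame in \(R\) of rank at least \(4\) having a spare cell.
    Then \(\rho \colon K_\F \to \E(\F)\) is an isomorphism. If
    \(u, u' \in K_\F\) are mapped into the same root subgroup, then
    \(\delta(u) \delta(u') = 0\).
\end{lemma}
\begin{proof}
    Take a frame of rank \(8\) in the spare cell and divide it into frames
    \(\F'\), \(\F''\) of rank \(4\). The group \(K = K_{\F \cup \F'}\) contains
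    \(K_\F\) and \(K_{\F'}\). If \(z \in K \cap \Ker(\rho)\), then \(\delta(z)\)
    is central in \(S\) and annihilates \(\delta(K_{\F''})\) by lemma
    \ref{orth}. Hence \(\delta(z) = 0\) and \(z = 1\). So we may identify \(K\)
    with \(\E(\F \cup \F')\).

    Let \(u \in 1 + V_{ij}\) and \(p \neq q\) be indices of \(\F'\). The set
    \(\{ g \in K \mid \delta(u) \delta(g) = 0 \}\) is a subgroup normalized by
    the centralizer of \(u\), in particular by \(1 + V_{ip}\) and
    \(1 + V_{qj}\). It contains \(1 + V_{pq}\) by lemma \ref{orth}. By
    \eqref{comm} it contains \(1 + V_{iq}\), and then \(1 + V_{ij}\).
\end{proof}

By lemmas \ref{embed}, \ref{square}, and \ref{z-unip}, for every small
\(x \in R\) there is a unique \(\hat x \in S\) such that \(\hat x^2 = 0\) and
\(\varphi\) maps the class of \(1 + x\) to the class of \(1 + \hat x\). It is
non-zero for \(x \neq 0\). In the situation of lemma \ref{square} we have
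\(\hat x = \delta(u)\) if \(u \in K_\F\) and \(\rho(u) = 1 + x \in 1 + V_{ij}\).
Hence for every small pair \((A, B)\)
\begin{equation} \label{add}
    \hat x \hat y = 0,
    \qquad
    \widehat{x + y} = \hat x + \hat y
    \qquad (x, y \in AB).
\end{equation}

\section{Construction of the ring isomorphism}

We say that small pairs \((A, B)\) and \((A', B')\), in this order, are
\emph{consecutive} if \(B' A = 0\) and they have a common spare cell. There is no
condition on \(B A'\).

\begin{lemma} \label{bracket}
    If \((A, B)\) and \((A', B')\) are consecutive, \(x \in AB\), and
    \(y \in A' B'\), then \(\widehat{xy} = \hat x \hat y - \hat y \hat x\).
\end{lemma}
\begin{proof}
    The element \(xy\) lies in \(A B'\), and the pair \((A, B')\) is small. From
    \((1 + x) (1 + y) = (1 + xy) (1 + y) (1 + x)\) we get
    \[
        (1 + \hat x) (1 + \hat y)
        = z\, (1 + \widehat{xy}) (1 + \hat y) (1 + \hat x)
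    \]
    for a central \(z \in S\). Take a frame of rank \(3\) in the common spare
    cell and \(0 \neq w \in V_{12}\). By \eqref{add} for the small pair
    \((A + A_1, B + B_2)\) we have \(\hat w \hat x = 0\). Similarly,
    \(\hat w \hat y = \hat w\, \widehat{xy} = 0\). Hence \(\hat w = z \hat w\)
    and \(z = 1\). It remains to note that
    \(\widehat{xy}\, \hat x = \widehat{xy}\, \hat y = 0\) by \eqref{add} for the
    small pairs \((A, B + B')\) and \((A + A', B')\).
\end{proof}

Consider frames of rank at least \(4\) having spare cells, and let
\(\hat V_{ij} = \{ \hat x \mid x \in V_{ij} \}\). We call such a frame
\emph{direct} if \(\hat V_{jk} \hat V_{ij} = 0\) for all distinct \(i\), \(j\),
\(k\), and \emph{reverse} if \(\hat V_{ij} \hat V_{jk} = 0\) for all distinct
\(i\), \(j\), \(k\). By lemma \ref{bracket} no frame has both properties.

\begin{lemma} \label{type}
    Either all these frames are direct, or all of them are reverse.
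\end{lemma}
\begin{proof}
    Let \(\F\) be such a frame. Add to it a cell with the index \(0\) in such a
    way that a spare cell remains. Identify \(K_{\F \cup \{0\}}\) with
    \(\E(\F \cup \{0\})\) by lemma \ref{square} and let \(K = K_\F\). The indices
    \(i\), \(j\), \(k\) below are non-zero. The right ideals
    \[
        I^+ = \sum_j \hat V_{j0} S,
        \qquad
        I^- = \sum_j \hat V_{0j} S
    \]
    are invariant under \(\sigma(K)\), because \(K\) normalizes the groups
    \(1 + \sum_j V_{j0}\) and \(1 + \sum_j V_{0j}\). By \eqref{add} we have
    \(\hat V_{j0} I^+ = \hat V_{0j} I^- = 0\). If
    \(\delta(K) \subseteq I^+ \cap I^-\), then the subgroup
    \(\{ g \mid \delta(g) \delta(K) = 0 \}\) contains all \(1 + V_{j0}\) and
    \(1 + V_{0j}\). So it contains \(K\), which is impossible. By lemma
    \ref{minimal}, either \(\delta(K) I^- = 0\) or \(\delta(K) I^+ = 0\).

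    Let \(i\), \(j\), \(k\) be distinct. In the first case the subgroup
    \(\{ g \mid \hat V_{jk} \delta(g) = 0 \}\) contains \(1 + V_{0j}\). It also
    contains \(1 + V_{i0}\) by \eqref{add} for the pair
    \((A_i + A_j, B_0 + B_k)\). Hence it contains \(1 + V_{ij}\), and \(\F\) is
    direct. In the second case the subgroup
    \(\{ g \mid \hat V_{ij} \delta(g) = 0 \}\) contains \(1 + V_{j0}\), and it
    contains \(1 + V_{0k}\) by \eqref{add}. Hence it contains \(1 + V_{jk}\), and
    \(\F\) is reverse.

    Both properties are preserved by shrinking and by omitting cells. Any two
    frames may be shrunk to parts of a single frame with a spare cell, so they
    have the same type.
\end{proof}

If we replace \(S\) by \(S^\op\) and \(\varphi(g)\) by \(\varphi(g)^{-1}\), then
reverse frames become direct. So we may assume that all frames are direct.

\begin{lemma} \label{mult}
    If \((A, B)\) and \((A', B')\) are consecutive, \(x \in AB\), and
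    \(y \in A' B'\), then \(\widehat{xy} = \hat x \hat y\).
\end{lemma}
\begin{proof}
    By lemma \ref{embed} there is a frame of rank \(5\) such that \(A_1 = A'\),
    \(B_2 = B'\), and the last three cells lie in the common spare cell. Write
    \(y = \sum_t y_t y_t'\) with \(y_t \in V_{13}\), \(y_t' \in V_{32}\). The
    first four cells form a direct frame, so
    \(\hat y = \sum_t \hat y_t \hat y_t'\) by lemma \ref{bracket} and
    \eqref{add}. The pair \((A + A_3, B + B')\) is small, hence
    \(\hat y_t' \hat x = 0\). Thus \(\hat y \hat x = 0\), and lemma
    \ref{bracket} applies.
\end{proof}

Now we pass from products of two root elements to arbitrary products. This
recovers the diagonal parts of all frames simultaneously.

\begin{lemma} \label{poly}
    Let \(v_1, \ldots, v_m \in R\) be small, \(m \geq 1\), and \(f\) be a
    non-commutative polynomial over \(\mathbb Z\) such that
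    \(f(v_1, \ldots, v_m) = 0\). Then
    \(f(\hat v_1, \ldots, \hat v_m) \neq 1\).
\end{lemma}
\begin{proof}
    Let \(v_j \in A^{(j)} B^{(j)}\) for a small pair \((A^{(j)}, B^{(j)})\) with
    a spare cell \(\gamma_j\). Denote by \(W \subseteq R\) the finite set of
    monomials in the \(v_j\) of degree at most \(\deg f\), including \(1\). By
    lemma \ref{shrink} there are a non-zero right ideal \(A\) and a frame with
    the indices \(-m, \ldots, m\) such that the cells \(j\) and \(-j\) lie in
    \(\gamma_j\) for \(j \geq 1\), and \(B_i w A = 0\) for all \(i\) and all
    \(w \in W\). Let \(A^* = \sum_{w \in W} w A\), so the pair \((A^*, B_0)\) is
    small.

    Suppose that \(a \in A^*\), \(v_j a \in A^*\), and \(x \in a B_0\). We claim
    that \(\hat v_j \hat x = \widehat{v_j x}\). Since \(B_j A_j = R\), by
    additivity we may assume that \(x = yz\) with \(y \in a B_j\) and
    \(z \in A_j B_0\). The pairs \((A^*, B_j)\) and \((A_j, B_0)\) are
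    consecutive, and so are \((A^{(j)}, B^{(j)})\) and \((A^*, B_j)\). In both
    cases the cell \(-j\) is spare. Both \(y\) and \(v_j y\) lie in
    \(A^* B_j\), so lemma \ref{mult} gives
    \[
        \hat v_j \hat x
        = \hat v_j \hat y \hat z
        = \widehat{v_j y}\, \hat z
        = \widehat{v_j y z}.
    \]

    Take \(0 \neq x \in a B_0\) for some \(a \in A\). By induction on the degree
    of a monomial and by additivity on \(A^* B_0\), the element
    \(f(\hat v_1, \ldots, \hat v_m)\, \hat x\) is the image of
    \(f(v_1, \ldots, v_m)\, x = 0\) under the hat map. So it is zero, while
    \(\hat x \neq 0\).
\end{proof}

\begin{theorem} \label{main}
    Let \(R\) and \(S\) be diffuse simple rings,
    \(\PE(R) \leq G \leq \PGL(R)\), and \(\PE(S) \leq H \leq \PGL(S)\). For
    example, \(G\) and \(H\) may be any non-trivial normal subgroups. Then every
    isomorphism \(\varphi \colon G \to H\) is standard.
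\end{theorem}
\begin{proof}
    By lemma \ref{normal}, \(\varphi\) maps \(\PE(R)\) onto \(\PE(S)\). Passing
    to \(S^\op\) if necessary, we assume that all frames are direct. Let
    \(\Sigma \subseteq R \times S\) be the unital subring generated by the pairs
    \((v, \hat v)\) for small \(v\). Its first projection contains \(\E(R)\). The
    group generated by all \(1 + \hat v\) covers \(\PE(S)\), so it contains the
    perfect group \(\E(S)\). By lemma \ref{normal} both projections of
    \(\Sigma\) are surjective.

    Hence \(\{ s \mid (0, s) \in \Sigma \}\) is an ideal of \(S\). It does not
    contain \(1\) by lemma \ref{poly}, so it is zero. This means that \(\Sigma\)
    is the graph of a surjective ring homomorphism \(\theta \colon R \to S\),
    which is an isomorphism since \(R\) is simple. By construction \(\theta\)
    induces \(\varphi\) on \(\PE(R)\). For every \(g \in G\) the element
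    \(\theta(g)^{-1} \varphi(g)\) centralizes \(\PE(S)\), so it is trivial by
    lemma \ref{normal}.
\end{proof}

If \(\E(R) \leq G \leq \GL(R)\), then by lemma \ref{normal} the center of \(G\)
consists of its central units. So an isomorphism between two such linear groups
is the product of a standard map and a homomorphism to the central units.

\section{Simple \(C^*\)-algebras}

In this section \(\cA\) and \(\cB\) are infinite-dimensional simple unital
\(C^*\)-algebras. The subscript \(0\) marks the identity component of a group,
and \(\PU(\cA) = \U(\cA) / \mathbb T\). For \(c \in \cA\) we write
\(\mathrm{ad}(c)\, y = cy - yc\).

\begin{theorem} \label{cstar-gl}
    Let \(\PE(\cA) \leq G \leq \PGL(\cA)\) and
    \(\PE(\cB) \leq H \leq \PGL(\cB)\). Then every isomorphism \(G \to H\) of
    abstract groups is induced by a linear or conjugate-linear isomorphism or
    anti-isomorphism of algebras. If such a group isomorphism exists, then
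    \(\cA\) is \(*\)-isomorphic to \(\cB\) or to \(\cB^\op\).
\end{theorem}
\begin{proof}
    By example \ref{ex-cstar} and theorem \ref{main}, the isomorphism is induced
    by a ring isomorphism \(\theta\) of \(\cA\) onto \(\cB\) or \(\cB^\op\).
    I.~Kaplansky \cite{kaplansky} proved that the domain of a ring isomorphism
    between semisimple complex Banach algebras is a direct sum of three ideals:
    a finite-dimensional one, one on which the map is linear, and one on which it
    is conjugate-linear. So \(\theta\) is linear or conjugate-linear. Composing
    it with the involution if necessary, we get a linear isomorphism onto
    \(\cB\) or \(\cB^\op\). Finally, \(C^*\)-algebras isomorphic as complex
    algebras are \(*\)-isomorphic \cite{gardner}.
\end{proof}

Unitary groups contain no root elements, so we first extend their isomorphisms
to the general linear groups. Let \(\diam(u)\) be the diameter of the spectrum of
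a unitary \(u\). The distance from \(u\) to \(\mathbb T\) is at most
\(\diam(u)\).

\begin{lemma} \label{spread}
    Let \(u, v \in \U(\cB)\). Suppose that for every \(\U_0(\cB)\)-conjugate
    \(v'\) of \(v\) there is \(\lambda \in \mathbb T\) with
    \(\| u v' - \lambda v' u \| \leq \varepsilon\). Then
    \(\diam(u) \diam(v) \leq 4 \varepsilon\).
\end{lemma}
\begin{proof}
    Represent \(\cB\) irreducibly on a Hilbert space. It contains no non-zero
    compact operators, so all spectral values are essential. Let
    \(\mu_1\), \(\mu_2\) and \(\nu_1\), \(\nu_2\) be spectral values of \(u\) and
    \(v\) realizing the diameters. Choose orthonormal approximate eigenvectors
    \(\xi_1, \xi_2, \xi_3\) of \(u\) for \(\mu_1, \mu_2, \mu_1\), and
    \(\eta_1, \eta_2, \eta_3\) of \(v\) for \(\nu_1, \nu_2, \nu_1\). By Kadison's
    transitivity theorem \cite[\S 5.4]{kr} some \(w \in \U_0(\cB)\) maps
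    \(\eta_1, \eta_2, \eta_3\) to \((\xi_1 + \xi_2) / \sqrt 2\),
    \((\xi_1 - \xi_2) / \sqrt 2\), \(\xi_3\). Let \(v' = w v w^*\). Up to
    arbitrarily small errors, evaluation at \(\xi_3\) gives
    \(|1 - \lambda| \leq \varepsilon\), and then
    \[
        \tfrac 1 2 |\mu_1 - \mu_2|\, |\nu_1 - \nu_2|
        = \| (u v' - v' u) \xi_1 \|
        \leq \varepsilon + |1 - \lambda|
        \leq 2 \varepsilon.
    \qedhere\]
\end{proof}

\begin{lemma} \label{continuity}
    Let \(\PU_0(\cA) \leq G \leq \PU(\cA)\) and
    \(\PU_0(\cB) \leq H \leq \PU(\cB)\). Then every isomorphism
    \(\varphi \colon G \to H\) is continuous.
\end{lemma}
\begin{proof}
    Take a self-adjoint \(h \in \cB\) with non-scalar \(e^{ih}\). Let
    \(a_n \in \U(\cA)\) represent the preimage of the class of \(e^{ih / n}\).
    Then \(a_1\) is non-scalar and \(a_1 \in \mathbb T a_n^n\). Choose non-zero
    positive contractions \(d, d' \in \cA\) with \(d d' = 0\). The non-scalar
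    unitary \(b = e^{id'}\) commutes with \(D = \overline{d \cA d}\).

    Write \(1 = \sum_j s_j d^2 t_j\) and put \(c_j = s_j d\). The identity
    \[
        y = \sum_j \mathrm{ad}(c_j) (d t_j y) + \sum_j d t_j y s_j d
    \]
    shows that
    \begin{equation} \label{onto}
        \cA = D + \sum_j \mathrm{ad}(c_j) \cA.
    \end{equation}
    Surjective operators between Banach spaces form an open set, so \eqref{onto}
    survives small perturbations of the \(c_j\). The closed subalgebra generated
    by the \(\U_0(\cA)\)-conjugates of \(a_1\) is a non-central Lie ideal. In a
    simple ring of characteristic different from \(2\), a subring that is a
    non-central Lie ideal is the whole ring \cite[chapter 1]{herstein}. So we may
    assume that the \(c_j\) in \eqref{onto} are polynomials in finitely many
    conjugates \(u_l a_1 u_l^*\), where \(u_l \in \U_0(\cA)\) and
    \(1 \leq l \leq k\).

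    Fix \(n\) and let \(a_{nl} = u_l a_n u_l^*\). The set of all \(c\) with
    \(\mathrm{ad}(c) \cA \subseteq \sum_l \mathrm{ad}(a_{nl}) \cA\) is a
    subalgebra, because
    \(\mathrm{ad}(c c') y = \mathrm{ad}(c) (c' y) + \mathrm{ad}(c') (y c)\). It
    contains the scalars and all \(a_{nl}\), hence all \(c_j\). Therefore the map
    \[
        \cA^k \times D \to \cA,
        \quad
        (y_1, \ldots, y_k, z) \mapsto
        \sum_l (a_{nl} y_l a_{nl}^* - y_l) + z
    \]
    is surjective. It commutes with the involution, so it is surjective on the
    skew-adjoint parts. There it is the derivative at zero of the smooth map
    \[
        (y_1, \ldots, y_k, z) \mapsto
        [a_{n1}, e^{y_1}] \cdots [a_{nk}, e^{y_k}]\, e^z \in \U(\cA).
    \]
    A \(C^1\)-map between Banach spaces with surjective derivative at a point is
    open at this point \cite{graves}. So the image contains a ball
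    \(\Omega_n = \{ g \in \U(\cA) \mid \| g - 1 \| < r_n \}\). Note that \(k\)
    does not depend on \(n\).

    Let \(g \in \Omega_n\), and let unitaries \(u\), \(v\) represent the images
    of \(g\), \(b\) under \(\varphi\). Then \(u = u' u''\), where \(u'\) is a
    product of \(2k\) unitary conjugates of \(e^{\pm ih / n}\) and \(u''\)
    commutes with \(v\) up to a scalar \(\lambda\). Hence
    \[
        \| u v - \lambda v u \| \leq 2 \| u' - 1 \| \leq 4 k \| h \| / n.
    \]
    Since \(\Omega_n\) is invariant under conjugation and
    \(\PU_0(\cB) \leq H\), the same estimate holds for every
    \(\U_0(\cB)\)-conjugate of \(v\), with its own \(\lambda\). By lemma
    \ref{spread} we get \(\diam(u) \leq 16 k \| h \| / (n \diam(v))\). Thus
    \(\varphi\) is continuous at the identity.
\end{proof}

\begin{theorem} \label{cstar-u}
    Let \(\PU_0(\cA) \leq G \leq \PU(\cA)\) and
    \(\PU_0(\cB) \leq H \leq \PU(\cB)\). Then every isomorphism
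    \(\varphi \colon G \to H\) of abstract groups is induced by a linear or
    conjugate-linear \(*\)-isomorphism \(\cA \to \cB\).
\end{theorem}
\begin{proof}
    By lemma \ref{continuity} both \(\varphi\) and \(\varphi^{-1}\) are
    continuous. Continuous homomorphisms of real Banach--Lie groups are analytic
    \cite[chapter III, \S 8]{bourbaki}. Complexifying the derivative of
    \(\varphi\), we get an isomorphism of Banach--Lie algebras
    \(\psi \colon \cA / \mathbb C \to \cB / \mathbb C\).

    The group \(\PGL(\cA)\) acts on \(\cA / \mathbb C\) by conjugation. This
    action is faithful by \ref{z-unip} and lemma \ref{normal}. The image of
    \(\PGL_0(\cA)\) is generated by the operators \(\exp \mathrm{ad}(x)\), and
    \(\psi\) conjugates \(\exp \mathrm{ad}(x)\) to
    \(\exp \mathrm{ad}(\psi(x))\). So \(\psi\) induces an isomorphism
    \(\PGL_0(\cA) \to \PGL_0(\cB)\) that coincides with \(\varphi\) on
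    \(\PU_0(\cA)\). By theorem \ref{cstar-gl} it is induced by a linear or
    conjugate-linear isomorphism or anti-isomorphism \(\theta\).

    For \(u \in \U_0(\cA)\) the element \(\theta(u)\) is a scalar multiple of a
    unitary and its spectrum lies in \(\mathbb T\). So it is unitary and
    \(\theta(u^*) = \theta(u)^*\). Since \(\U_0(\cA)\) spans \(\cA\), the map
    \(\theta\) preserves the involution. If \(\theta\) is an anti-isomorphism, we
    replace it by \(a \mapsto \theta(a^*)\). Now \(\theta\) is a linear or
    conjugate-linear \(*\)-isomorphism inducing \(\varphi\) on \(\PU_0(\cA)\).

    For \(g \in G\) the element \(\theta(g)^{-1} \varphi(g)\) centralizes
    \(\PU_0(\cB)\). Hence it acts trivially on the Lie algebra of this group, and
    so on \(\cB / \mathbb C\). It follows that \(\varphi(g) = \theta(g)\).
\end{proof}

The centers of \(\GL(\cA)\) and \(\U(\cA)\) consist of scalars, and a
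conjugate-linear \(*\)-isomorphism onto \(\cB\) gives a linear one onto
\(\cB^\op\). Conversely, inversion identifies the groups of \(\cB\) with those of
\(\cB^\op\). Hence theorems \ref{cstar-gl} and \ref{cstar-u} imply the second
theorem of the introduction.

\end{document}
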